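\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\swapnumbers
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Rb}{\overline{\mathcal R}}
\newcommand{\Lb}{\overline{\mathcal L}}
\newcommand{\Vh}{\widehat V}
\newcommand{\ov}{\overline}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\hgt}{h}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
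\newtheorem{notation}[proposition]{Notation}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\begin{document}

\title{On the height of the moduli space of stable marked curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every genus, the height of the moduli stack $\Mb_{g,n}$ over $\Z$ with respect to the line bundle $\sum L_i^2\psi_i$, metrized by the conformal radii of the Strebel discs. The curvature of this metric is Kontsevich's form, so these heights are the arithmetic counterparts of the Witten--Kontsevich volumes. We prove that they are piecewise given by rational polynomials and logarithms of linear forms in the $L_i$, and that a finite recursion computes them. The proof deforms the Strebel metric, through singular semipositive metrics, into the N\'eron--Tate metrics of Jacobians and Prym varieties.
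\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\Mb_{g,n}$ be the moduli stack of stable curves of genus $g$ with $n\ge1$ marked points. It is smooth and proper over $\Z$, of relative dimension $d=3g-3+n$. The geometric intersection numbers of its cotangent lines $\psi_1,\dots,\psi_n$ are collected in the polynomials
\[
V_{g,n}(L)=\frac1{d!}\Big(\sum_{i=1}^nL_i^2\psi_i\Big)^{d},\qquad L=(L_1,\dots,L_n).
\]
M.~Kontsevich \cite{Kon} proved Witten's conjecture by interpreting them as volumes. Strebel's theorem identifies smooth marked curves with metric ribbon graphs of perimeters $L_i$, and on the space of such graphs $\sum L_i^2\psi_i$ is represented by an explicit form; see also \cite{Zv}. The volumes satisfy a recursion parallel to that of M.~Mirzakhani \cite{Mir}; see \cite{BCSW,ABC}.

The arithmetic analogue of a volume is the $(d+1)$-fold self-intersection of a metrized line bundle. Such numbers have been computed for modular curves \cite{Kue} and for orthogonal and unitary Shimura varieties \cite{Ho,BH}; see \cite{FYZ} for function fields. J.\,I.~Burgos~Gil and J.~Kramer \cite{BK} extended the adelic intersection theory of X.~Yuan and S.\,W.~Zhang \cite{YZ} by means of the relative energy, and expressed the height of the universal abelian variety through that of its base. They name the moduli space of stable marked curves as a further setting for these techniques.

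On $\Mb_{g,n}$ there are identities between metrized tautological line bundles, notably the Riemann--Roch isometry of G.~Freixas \cite{Fr}. They do not evaluate a top self-intersection. The inductions used for Shimura varieties rest on sections whose divisors are again Shimura varieties, and nothing comparable is available for curves of large genus. We know of no earlier determination of a height of $\Mb_{g,n}$ in arbitrary genus with respect to a big line bundle. This paper gives one for Kontsevich's geometry.

\subsection{Main results}
Let $C$ be a Riemann surface with marked points $p_i$ and local coordinates $z_i$. The \emph{Strebel metric} on the $\R$-line bundle $\sum L_i^2\psi_i$ is defined by
\begin{equation}\label{eq:strebel}
\log\Big\Vert\bigotimes_i\dd z_i^{\otimes L_i^2}\Big\Vert=\sup\sum_iL_i^2\log\operatorname{rad}(D_i).
\end{equation}
The supremum runs over pairwise disjoint discs $D_i\ni p_i$, and $\operatorname{rad}$ is the conformal radius in the coordinate $z_i$. For $n=1$ this is the injective Poincar\'e (or Hahn) metric on the relative dualizing sheaf of the universal curve. The metric is continuous on $\Mb_{g,n}(\C)$ and semipositive, and its Monge--Amp\`ere measure is Kontsevich's measure. We write $\Lb(L)$ for the metrized line bundle and put
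\[
\Vh_{g,n}(L)=\frac{\Lb(L)^{d+1}}{(d+1)!}.
\]

The main result is Theorem~\ref{thm:main}. For all $g$ and $n$, on each chamber of a rational hyperplane arrangement,
\begin{equation}\label{eq:elem}
\Vh_{g,n}(L)=P_0(L)+\sum_jP_j(L)\log|l_j(L)|,
\end{equation}
with finitely many polynomials $P_j$ and linear forms $l_j$ over $\Q$, and a finite recursion computes this expression. In particular, the height $\ov\psi{}^{\,3g-1}$ of the universal curve lies in $\Q+\sum_p\Q\log p$. For example, $\ov\psi{}^{\,2}=-\frac1{144}-\frac19\log2$ on the stack $\Mb_{1,1}$.

The principal tool is the cutting formula of Theorem~\ref{thm:cut}. We add to the extremal problem \eqref{eq:strebel} the condition that the surface carry a flow with sources $r_i$, where $|r_i|\le L_i$. This produces a semipositive adelic line bundle, whose height is an explicit sum over stable graphs of integrals of the $\Vh_{g',n'}$. For $r=0$ the bundle is $\Lb(L)$. For $|r_i|=L_i$ it is the pull-back, by an Abel--Jacobi map, of the invariant line bundle on the universal abelian variety studied in \cite{BK}.

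Theorem~\ref{thm:rel} draws three consequences. The first is an arithmetic version of the theta relations of R.~Hain \cite{Ha}. It only gives information near the hyperplanes $\sum\pm L_i=0$, because the sources of a flow sum to zero. The second removes this restriction: for flows twisted by an \'etale double cover the sources are arbitrary, and we obtain $\Vh_{g,n}$ everywhere, up to a polynomial. The third consists of arithmetic string and dilaton equations. The first and third relations then determine the polynomial.

Several ideas come from earlier work. Envelopes with growing singularities, and the holomorphic discs that foliate them, were studied by J.~Ross and D.~Witt Nystr\"om \cite{RW}. Max flow--min cut duality was brought to minimal area problems by M.~Headrick and B.~Zwiebach \cite{HZ}. Our computation of the Levi form is related to those for extremal length in \cite{LS,Miy}. The final elimination is a variant of arguments in \cite{Io,CGJZ}.

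For $g\ge2$ we obtain a recursion and not a closed formula, and we have not evaluated it numerically. The Weil--Petersson and Hodge metrics are not treated.

\subsection{Outline}
Section~\ref{sec:an} constructs the metrics and proves that they are semipositive. Section~\ref{sec:ad} proves an induction formula for adelic line bundles with toroidal singularities. Section~\ref{sec:cut} contains the cutting formula and the three relations. Section~\ref{sec:main} treats genus zero and then proves the main theorem.

\section{Analytical prerequisites}\label{sec:an}

\begin{notation}
A metric has weight $\varphi$ if $\Vert s\Vert=|s|e^{-\varphi}$, and $\ddc=\frac i\pi\partial\bar\partial$. Lengths, areas and Dirichlet integrals on a Riemann surface are divided by $2\pi$. The annulus $\{1<|z|<e^M\}$ has modulus $M$. For a real vector, $|y|$ is the $\ell^1$-norm, and $\one=(1,\dots,1)$.
\end{notation}

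\subsection{Moduli spaces and conical functions}
For $g\ge1$, let $\Rb_{g,n}$ be the complex stack of connected admissible double covers of stable marked curves, \'etale away from the nodes, together with a lift of each marked point. It is smooth, proper and finite over $\Mb_{g,n}$, with normal crossings boundary \cite{ACV}.

Throughout, $X$ is a finite product of stacks $\Mb_{g,n}$ and $\Rb_{g,n}$. It parametrizes possibly disconnected curves $C$. We write $U$ for the locus of smooth curves and $d$ for its complex dimension. We call $X$ \emph{untwisted} if it has no factor $\Rb_{g,n}$, and then regard it over $\Z$. Let $\V$ be the real local system of rank one on $C$ that is the sign system on components carrying a double cover and is trivial on the others. It is trivialized at the marked points.

A \emph{multicurve} is a set of disjoint, essential, non-peripheral, pairwise non-isotopic simple closed curves. Monodromy classes of multicurves index the closed strata $G$ of $X$, including $X$ itself. We parametrize a stratum by a smooth stack $X_G$ on which its set $E(G)$ of nodes is labelled. We write $a_G$ for the degree of $X_G$ over its image and $U_G$ for its open part. For $\Mb_{g,n}$, the index $G$ is a stable graph, $X_G=\prod_v\Mb_{g(v),n(v)}$, and $a_G=|\operatorname{Aut}G|$. If no node is ramified, we take $X_G$ to be again a product as above. The conormal bundle of the branch $D_e$ is then $\psi_{e'}+\psi_{e''}$, where $e',e''$ are the two points over the node $e$.

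\begin{definition}
A \emph{conical function} $Z$ is a monodromy-invariant family of functions on the cones $\R_{\ge0}^\Gamma$, one for each multicurve $\Gamma$, homogeneous of degree one and compatible with restriction to faces. It is \emph{admissible} if it is concave, non-negative and Lipschitz. Then $Z$ is non-decreasing, and we put
\[
\Delta_\Gamma=\{x\in\R^\Gamma\mid\langle x,y\rangle\ge Z(y)\text{ for all }y\ge0\},\qquad\Delta_G=\Delta_{E(G)}.
\]
We write $\partial^\circ\Delta_G$ for the set of boundary points $x$ that have a unique inner unit normal $\nu(x)$, with all coordinates positive. For $x\in\Delta_G$, the \emph{slice} $Z_x$ is the admissible function on $X_G$ given by
\[
Z_x(y')=\min\{\langle x',y'\rangle\mid(x,x')\in\Delta_{E(G)\sqcup\Gamma'}\},\qquad y'\in\R_{\ge0}^{\Gamma'}.
\]
\end{definition}

The set $\Delta_\Gamma$ projects onto $\Delta_I$ for $I\subseteq\Gamma$. Membership in $\Delta_\Gamma$ does not depend on $x_e$ once $x_e$ exceeds the Lipschitz constant.

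\subsection{Extremal decompositions}
A \emph{configuration} of type $\Gamma$ on $C$ consists of pairwise disjoint discs $D_i\ni p_i$ and annuli with cores $\gamma\in\Gamma$. We write $M_i=\log\operatorname{rad}(D_i)$ and $M=(M_\gamma)$ for the moduli. Annuli may be absent, in which case $M_\gamma=0$. For $L\in\R_{\ge0}^n$ and admissible $Z$, put
\begin{equation}\label{eq:A}
A_{L,Z}(C)=\sup\Big(\sum_iL_i^2M_i+Z(M)\Big),
\end{equation}
the supremum running over configurations of all types. Omitting the discs with $L_i=0$ does not change it. The function $-A_{L,Z}$ is the weight of a metric on $\sum L_i^2\psi_i$ over $U$, and $Z=0$ gives the Strebel metric.

Let $L>0$, and let $\varrho$ be a conformal metric equal to $L_i|\dd z_i/z_i|(1+O(z_i))$ near $p_i$. Its reduced area $\area(\varrho)$ is the limit, as $\varepsilon\to0$, of the area of $\{|z_i|>\varepsilon\text{ for all }i\}$ plus $\sum L_i^2\log\varepsilon$. Suppose that loops around $p_i$ have length at least $L_i$, and that curves in the class $\gamma$ have length at least $\ell_\gamma$. The length--area inequality then reads
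\begin{equation}\label{eq:la}
\area(\varrho)\ge\sum L_i^2M_i+\sum\ell_\gamma^2M_\gamma .
\end{equation}
Equality forces $\varrho$ to be the cylinder metric on each $D_i$. We call $\varrho$ \emph{feasible} if one can take $(\ell_\gamma^2)\in\Delta_\Gamma$ for every $\Gamma$. In that case $A_{L,Z}\le\area(\varrho)$.

We use the following classical theorem; see \cite{Je}, \cite[\S\S21--23]{St}, and \cite{Ku}.

\begin{theorem}\label{thm:js}
Let $L>0$ and $x\in\R_{\ge0}^\Gamma$. Exactly one configuration of type $\Gamma$ maximizes $\sum L_i^2M_i+\langle x,M\rangle$. It consists of the maximal discs and cylinders of a quadratic differential $q$ with closed trajectories, holomorphic except for double poles at the $p_i$. The discs have circumferences $L_i$. Each class $\gamma\in\Gamma$ has $q$-length at least $\sqrt{x_\gamma}$, with equality if $M_\gamma>0$.
\end{theorem}

The next lemma describes \eqref{eq:A} at the boundary. Near a point $C_0\in U_G$, we write the nodes as $z_{e'}z_{e''}=s_e$ and put $m_e=-\log|s_e|$.

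\begin{lemma}\label{lem:deg}
\begin{enumerate}
\item The function $A_{L,Z}-Z(m)$ is bounded near $C_0$, uniformly for bounded $L$ and bounded Lipschitz constant.
\item Let $C_k\to C_0$ and $L_k\to L$. Suppose that, locally uniformly in $(\delta,y')$,
\begin{equation}\label{eq:tan}
Z(m_k+\delta,y')-Z(m_k)\longrightarrow\langle x,\delta\rangle+Z_x(y').
\end{equation}
Then $A_{L_k,Z}(C_k)-Z(m_k)$ converges to $A_{(L,\sqrt x),Z_x}$ of the normalization of $C_0$, where $e'$ and $e''$ have weight $\sqrt{x_e}$.
\end{enumerate}
In particular, $A_{L,Z}$ is continuous on $U$. The Strebel metric is continuous on $X\times\R_{\ge0}^n$, and it restricts on each stratum to the Strebel metric with weight zero at the nodes.
\end{lemma}

\begin{proof}
(i) Every configuration satisfies $M_i\le c$ and $M_e\le m_e+c$, and all its other annuli have modulus at most $c$. This gives the upper bound. Fixed small discs and the plumbing annuli give the lower bound.

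(ii) Shrink a configuration on the normalization slightly and transplant it to $C_k$. The discs at $e'$ and $e''$ join to an annulus of modulus at least $m_e+M_{e'}+M_{e''}-o(1)$. With \eqref{eq:tan}, this proves the lower estimate.

Conversely, take nearly maximal configurations on $C_k$ and pass to a subsequence. As $Z$ is Lipschitz, we may discard the annuli whose moduli tend to zero. These include all annuli that cross a neck. Each remaining annulus is isotopic either to a neck or to a fixed curve on the normalization. Those of the second kind converge by normal families, and so do the discs with $M_i$ bounded below. If $M_i\to-\infty$, then $L_i=0$ by (i), and the disc may be discarded.

Write $M_e=m_e+\delta_e$. If $\delta_e\to-\infty$, then monotonicity, \eqref{eq:tan} and (i) give $x_e=0$, and this term contributes nothing to the upper limit. Otherwise let $\zeta$ be a uniformizing coordinate of the annulus. Normalized at its two ends, the annulus converges to discs at $e'$ and $e''$. The circular mean of $\log|z_{e'}/\zeta|$ is constant along the neck, so $\delta_e\to M_{e'}+M_{e''}$. All limit domains are disjoint, and \eqref{eq:tan} gives the upper estimate.
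\end{proof}

\subsection{Flows and length constraints}
Let $r\in\R^n$ have sum zero on each component of $C$ on which $\V$ is trivial. A \emph{flow} is a class $a\in H^1(C\setminus\{p_i\},\V)$ with period $r_i$ around $p_i$. For a simple closed curve, $|a_\gamma|$ denotes the absolute value of its period, taken to be zero if $\V$ is non-trivial along $\gamma$.

\begin{definition}\label{def:std}
A pair $(L,Z)$ with $L>0$ is \emph{standard} if it is of one of two kinds.
\begin{enumerate}[label=(\alph*)]
\item $Z=Z_r$ with $|r_i|\le L_i$, where $Z_r(M)=\min_a\sum a_\gamma^2M_\gamma$, the minimum running over all flows.
\item $X=\Mb_{g,n+1}$ with $g\ge1$, $L_{n+1}<L_i$ for $i\le n$, and $Z(M)=\tau\sum L_i^2M_{\gamma_i}$ with $0\le\tau\le1$. Here $\gamma_i$ stands for a curve of $\Gamma$, if there is one, that bounds a disc whose marked points are $p_i$ and $p_{n+1}$.
\end{enumerate}
\end{definition}

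In both cases $Z$ is admissible, and $\Delta_\Gamma=\{(\ell_\gamma^2)\mid\ell\in K_\Gamma\}$ for a convex polyhedron $K_\Gamma\subseteq\R_{\ge0}^\Gamma$. In case (a), $\ell\in K_\Gamma$ if and only if some flow has $|a_\gamma|\le\ell_\gamma$. By linear programming duality, this is equivalent to
\begin{equation}\label{eq:mincut}
\sum_\gamma\ell_\gamma\,|\text{jump of $f$ at }\gamma|\ \ge\ \langle r,f\rangle:=\sum_ir_if(p_i)
\end{equation}
for all flat sections $f$ of $\V$ on $C\setminus\Gamma$.

The function $Z_r$ is the energy of an electrical network with resistances $M_\gamma$. It is quadratic in $r$ and smooth on open cones. For $\rho$ in the open cone of $G$, the minimizing currents $a_e(\rho)$ are unique and linear in $r$, and $x=\nabla Z_r(\rho)=(a_e^2)$. The slice $Z_x$ is the flow function on $X_G$ with the additional sources $\pm a_e$ at $e',e''$. Thus $((L,\sqrt x),Z_x)$ is again standard if $x>0$.

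Condition \eqref{eq:tan} holds whenever $m_k/|m_k|\to\rho$. For the upper bound, extend the currents $a(m_k)$ optimally. For the lower bound, note that the minimizing currents converge to $a(\rho)$ on $E(G)$. In case (b), the function $Z$ is linear and \eqref{eq:tan} is trivial.

Let $q$ be a differential as in Theorem~\ref{thm:js}, with cylinders $\Gamma$ of circumferences $\ell_\gamma$ and moduli $M_\gamma>0$. We call $q$ \emph{balanced} if $Z(M)=\sum\ell_\gamma^2M_\gamma$ and the $q$-lengths of every multicurve $\Gamma'\supseteq\Gamma$ lie in $K_{\Gamma'}$. The heights $h_\gamma=\ell_\gamma M_\gamma$ then satisfy
\begin{equation}\label{eq:normal}
\langle h,\ell'-\ell\rangle\ge0\qquad(\ell'\in K_\Gamma).
\end{equation}
We write $\lambda=\sqrt q$. The \emph{horizontal length} of a curve is the integral of $|\re\lambda|$. For classes disjoint from $\Gamma$, including the peripheral ones, its infimum equals the $q$-length, since their geodesics are horizontal.

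\begin{proposition}\label{prop:bal}
Let $(L,Z)$ be standard. Every $C\in U$ carries a unique balanced differential $q$. Its domains form the unique maximizing configuration in \eqref{eq:A}, and its horizontal lengths lie in $K_{\Gamma'}$ for \emph{every} multicurve $\Gamma'$.
\end{proposition}

\begin{proof}
Only finitely many classes contain an annulus of modulus greater than a given positive number. Discarding the annuli whose moduli tend to zero and using normal families, we find a maximizing configuration $M$. Let $\Gamma$ consist of its annuli, and let $\Gamma'\supseteq\Gamma$.

Denote by $J(x)$ the maximum in Theorem~\ref{thm:js} for $\Gamma'$. Let $x$ minimize $J$ on $\Delta_{\Gamma'}$, and let $M^*$ be the corresponding configuration. By uniqueness, $M^*$ is the gradient of $J$ at $x$. Hence $Z(M^*)=\langle x,M^*\rangle$, and
\[
J(x)\le A_{L,Z}\le\sum L_i^2M_i+\langle x,M\rangle\le J(x).
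\]
So $M=M^*$. As $\Gamma'$ was arbitrary, $M$ comes from a balanced differential.

Now let $q$ be any balanced differential. We prove the assertion on horizontal lengths.

\emph{Case} (a). For a smooth section $f$ of $\V$ that is constant near the marked points, let $v(f)$ be the integral over $t>0$ of the horizontal length of $\{|f|=t\}$. By the coarea formula, $v(f)=\frac1{2\pi}\int|\dd f\wedge\re\lambda|$, so $v$ is a seminorm. By \eqref{eq:normal} and duality, there is a flat section $f_0$ on $C\setminus\Gamma$ with jumps $h_\gamma$ and $\langle r,f_0\rangle=\langle h,\ell\rangle$. Interpolating it monotonically across the cylinders, we get $v(f_0)=\langle r,f_0\rangle$.

Let $f$ be arbitrary, and put $f_1=f_0+\varepsilon f$ with $\varepsilon>0$ small. Every curve of $\Gamma$ is isotopic to a component of a level set of $|f_1|$. Hence almost every level set $\{|f_1|=t\}$ is disjoint from $\Gamma$ up to isotopy. Since $q$ is balanced and $|r_i|\le L_i$, there is a flow whose periods on the components of this level set are bounded by their horizontal lengths. Apply Stokes' theorem on $\{|f_1|>t\}$, where the sign of $f_1$ trivializes $\V$, and integrate over $t$. This gives $v(f_1)\ge\langle r,f_1\rangle$, and therefore
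\[
\varepsilon v(f)\ge v(f_1)-v(f_0)\ge\varepsilon\langle r,f\rangle .
\]
Letting $f$ approximate a flat section on $C\setminus\Gamma'$, we obtain \eqref{eq:mincut}.

\emph{Case} (b). There is nothing to prove if $\Gamma=\emptyset$. Otherwise $\Gamma=\{\gamma_i\}$, with $\ell=\sqrt\tau L_i$. The critical graph of the pair of pants cut off by $\gamma_i$ contains a simple cycle parallel to $\gamma_i$. If it is a theta graph, map the edge between the faces $p_i$ and $p_{n+1}$ linearly onto the edge between the faces $\gamma_i$ and $p_{n+1}$. The latter edge is shorter by $L_i-\ell\ge0$. If it is not a theta graph, collapse the complement of the cycle to a point.

Composing with the projection along vertical leaves, we obtain a retraction of the pair of pants onto $\gamma_i$. It kills the loop around $p_{n+1}$ and does not increase horizontal length. It sends any curve of type $\gamma_j$ to a curve homotopic to $\gamma_i$ if $j=i$, and to a loop around $p_j$ otherwise. So that curve has horizontal length at least $\sqrt\tau L_j$.

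In both cases $|q|^{1/2}$ is feasible, and its reduced area is the value of its own configuration. That configuration is therefore maximal. Two balanced differentials coincide by the equality case of \eqref{eq:la}.
\end{proof}

\subsection{Plurisubharmonicity}

\begin{proposition}\label{prop:psh}
Let $(L,Z)$ be standard and $\varphi=-A_{L,Z}$.
\begin{enumerate}
\item The function $\varphi$ is plurisubharmonic and locally of class $C^{1,1}$ on $U$.
\item The measure $(\ddc\varphi)^d$ vanishes on every open set on which the balanced differential has a cylinder.
\item For $Z=0$, one has $(\ddc\varphi)^d=(2\omega_K)^d$, where $\omega_K$ is Kontsevich's form, normalized as in \cite{ABC}.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Deform $C$ to $C'$ by a Beltrami coefficient $\mu$ supported away from the marked points. The Dirichlet integrals of $\re\lambda$ and $\im\lambda$ change by $\mp\frac1\pi\re\int\mu q+O(\Vert\mu\Vert_\infty^2)$. By Proposition~\ref{prop:bal}, the conformal metric $|\re\lambda|_{C'}$ is feasible. This bounds $A_{L,Z}(C')$ from above.

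For a lower bound, use the same domains on $C'$, with moduli $M'$. By Dirichlet's principle, $h_\gamma^2/M'_\gamma$ is at most the new Dirichlet integral $D'_\gamma$ of $\im\lambda$ on the annulus. The old one is $D_\gamma=\ell_\gamma^2M_\gamma$. For $\ell'\in K_\Gamma$, inequality \eqref{eq:normal} gives
\[
\sum\ell_\gamma'^2M'_\gamma\ge\sum\big(2\ell'_\gamma h_\gamma-h_\gamma^2/M'_\gamma\big)\ge Z(M)-\sum(D'_\gamma-D_\gamma).
\]
The discs are treated in the same way, as limits of annuli. Thus
\[
\varphi(C')=\varphi(C)+\frac1\pi\re\int\mu q+O(\Vert\mu\Vert_\infty^2),
\]
with a locally uniform constant. Hence $\varphi$ is $C^{1,1}$ and $q$ is a Lipschitz function of $C$. It remains to show that the Levi form is non-negative almost everywhere.

Let $\Sigma$ be the normalized double cover on which $\lambda$ is defined, and let $\tilde\gamma$ be the preimage of $\gamma$, oriented by $\lambda$. Decompose $U$ into countably many sets on which the following are constant: a period chart of the stratum of $q$, the cycles $\tilde\gamma$, and the smallest face of $K_\Gamma$ containing $\ell$. On such a set, let $W$ be the space of cycles $\sum k_\gamma\tilde\gamma$ with $k$ orthogonal to the directions of that face. The periods of $\lambda$ on $W$ are constant. The class $\im[\lambda]$ is dual to $\pm\sum h_\gamma\tilde\gamma$, which lies in $W$ by \eqref{eq:normal}.

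Almost every point is a density point of one of these sets and a point of differentiability of $q$. There we may differentiate these two statements along a holomorphic parameter $z$, with Beltrami coefficient $\mu$. The derivative $\partial_{\bar z}q$ is tangent to the stratum and fixes the curve. So $\beta=\partial_{\bar z}q/2\lambda$ is holomorphic on $\Sigma$ and $\partial_{\bar z}[\lambda]=[\beta]$. The form $\beta$ has zero periods on $W$, and $\partial_z[\lambda]-[\bar\beta]=2i\,\partial_z\im[\lambda]$ is dual to an element of $W\otimes\C$. The $(0,1)$-part of $\partial_z\lambda$ is $\mu\lambda$. Therefore
\[
\partial_{\bar z}\partial_z\varphi=\frac1{2\pi}\int_C\mu\,\partial_{\bar z}q=\frac i{4\pi}\int_\Sigma\beta\wedge\partial_z[\lambda]=\frac i{4\pi}\int_\Sigma\beta\wedge\bar\beta\ge0 .
\]

(ii) For small $t\in\C$, change the modulus of each cylinder to $M_\gamma(1+\re t)$ and twist it by the angle $M_\gamma\im t$. With the appropriate orientation of the twist, this is a non-constant holomorphic disc in $U$. The differentials stay balanced. So $\varphi$, computed in the uniformizing coordinates of the $D_i$, is affine in $\re t$. Hence $\varphi$ is maximal on the open set in question.

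(iii) On the top-dimensional cells, the last display shows that $\ddc\varphi$ is a universal multiple of the pull-back of the intersection form under $C\mapsto[\lambda]$. Indeed, that pull-back has no $(0,2)$-part, because $\beta\wedge\beta'=0$. By \cite{BeKo} it is a multiple of $\omega_K$. The constant is fixed by the total masses, which agree by Lemma~\ref{lem:deg} and \cite{Kon,Zv}.
\end{proof}

\begin{lemma}\label{lem:nt}
Let $Z=Z_r$ and $L_i=|r_i|>0$. Let $\lambda$ be the differential of the third kind with values in $\V\otimes\C$ that has real periods, equal to $2\pi r_i$ around $p_i$. Then $A_{L,Z}=\area(|\lambda|)$. In particular, $A_{L,Z}$ is a quadratic form in $r$.
\end{lemma}

\begin{proof}
The form $\im\lambda$ is exact, so $\lambda^2$ has closed trajectories. The flow $\re\lambda/2\pi$ shows that $|\lambda|$ is feasible. The values of a primitive of $\pm\im\lambda$ on the critical graph define a flat section $f$ on $C\setminus\Gamma$ with jumps $h_\gamma$. By Stokes' theorem, $\langle r,f\rangle=\langle h,\ell\rangle$. Now \eqref{eq:mincut} gives \eqref{eq:normal}, so $\lambda^2$ is balanced.
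\end{proof}

\section{Adelic line bundles with toroidal singularities}\label{sec:ad}

\subsection{Polyhedral approximation}

\begin{lemma}\label{lem:poly}
Let $Z$ be admissible. There are admissible functions $Z^j$, with polyhedra $\Delta_G^j$ having rational normals, such that the following hold.
\begin{enumerate}
\item The $Z^j$ have a common Lipschitz constant and converge to $Z$ uniformly on $\{|y|=1\}$.
\item For almost every line parallel to $\one$, meeting $\partial\Delta_G$ in $x$ and $\partial\Delta^j_G$ in $x^j$, one has $x^j\to x$ and $Z^j_{x^j}\to Z_x$. For large $j$, one has $x^j\in\partial^\circ\Delta_G^j$ if and only if $x\in\partial^\circ\Delta_G$, and in that case $\nu(x^j)\to\nu(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta_k=j^{k-d-1}$. Call $\rho\ge0$ a \emph{test vector} if $|\rho|=1$ and its coordinates lie in $\delta_k\Z$, where $k$ is the size of its support. Define $\Delta_\Gamma^j$ by the inequalities $\langle x,\rho\rangle\ge Z(\rho)$ for all test vectors. Those supported in $I$ include a full grid of mesh $\delta_{|I|}$. Hence
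\begin{equation}\label{eq:grid}
\Delta_I\subseteq\Delta_I^j\subseteq\Delta_I-c\,\delta_{|I|}\one .
\end{equation}

Let $x\in\Delta^j_{\Gamma\setminus e}$, and let $\rho=(\rho',\rho_e)$ be a test vector with $\rho_e>0$ and support of size $k$. Since $\rho_e\ge\delta_k$, we have $\langle x,\rho'\rangle\ge Z(\rho')-c\delta_{k-1}\ge Z(\rho)-c'\rho_e$. So $(x,c')\in\Delta_\Gamma^j$. This proves compatibility with faces and (i).

For (ii), first let $x\in\partial^\circ\Delta_I$ and $x^j=x-s\one$. Then $0\le s\le c\delta_{|I|}$. By \eqref{eq:grid}, limit points of the fibres of $\Delta^j$ over $x^j$ lie in the fibre of $\Delta$ over $x$. Conversely, let $(x,x')\in\Delta_{I\sqcup J}$ and $\varepsilon>0$. We claim that $(x^j,x'+\varepsilon\one)\in\Delta^j_{I\sqcup J}$ for large $j$.

The inequality for a test vector $(\rho_I,\rho_J)$ holds if $\rho_J=0$, and also if $\varepsilon|\rho_J|\ge s$. If $\rho_J\ne0$ and $\rho_I$ has full support, the latter condition holds, because $|\rho_J|\ge\delta_{|I|+1}$. In the remaining case $\rho_I$ lies on a proper face and $|\rho_J|<s/\varepsilon$. On proper faces we have $\langle x,\rho_I\rangle\ge Z(\rho_I)+c''|\rho_I|$ with $c''>0$, since $x\in\partial^\circ\Delta_I$. This margin proves the claim. So the slices converge, and so do the normals, by convexity.

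Almost every other point of $\partial\Delta_G$ has a unique normal, with support $I\subsetneq E(G)$. By Fubini's theorem, we may assume that it is interior to the fibre over $x_I\in\partial^\circ\Delta_I$. By what has just been proved, $x^j$ then lies over $\partial\Delta_I^j$ for large $j$. So $x^j\notin\partial^\circ\Delta^j_G$. Slices of converging convex sets over interior points converge, which completes the proof.
\end{proof}

\subsection{Tame line bundles}
On a tubular neighbourhood of each boundary branch $D_e$, put $t_e=-\log\Vert s_e\Vert$ for a smooth metric on $\mathcal O(D_e)$, where $s_e$ is an equation of $D_e$. Let $y_e=\chi(t_e)$, where $\chi$ is smooth and non-decreasing, vanishes for $t\le t_0$, and has slope one for large $t$. We take $t_0$ so large that $X$ is covered by finitely many charts in each of which $y_e\ne0$ only for the coordinate branches. Then $Z(y)$ is a well-defined function on $U$. For admissible $Z$, the function $-Z(y)=\max_x(-\langle x,y\rangle)$ is quasi-plurisubharmonic.

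Let $X$ be untwisted. Intersection numbers on stacks are computed on a generically finite cover by a projective scheme and divided by the degree. A rational piecewise linear $Z$ defines an $\R$-Cartier divisor on a toroidal modification of $X$ over $\Z$, with continuous Green function $Z(y)$. We denote this arithmetic divisor by $\ov Z$.

If such a $Z$ is admissible with Lipschitz constant $c$, then $\ov H-\ov Z$ is nef for an arithmetically ample $\ov H$ depending only on $c$. Indeed, let $Y$ be a vertical or horizontal curve in the modification, lying generically over $U_G$. Choose a vertex $x$ of $\Delta_G$ such that $\prod s_e^{x_e}$ generates $\mathcal O(-Z)$ at the generic point of $Y$. The inequality $Z(y,y')\le\langle x,y\rangle+c|y'|$, applied at every place, bounds the degree of $\ov Z$ on $Y$ by that of $\sum x_e\ov D_e+c\,\ov{\partial X_G}$. These bundles form a bounded family.

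By Lemma~\ref{lem:poly}, every admissible $Z$ therefore defines an adelic divisor $\ov Z$ in the sense of \cite{YZ}, and $\ov H-\ov Z$ is nef.

\begin{definition}
A \emph{tame line bundle} is $\ov P=\ov N-\ov Z+(0,f)$, where $\ov N$ is a smoothly metrized $\R$-line bundle on $X$, the function $Z$ is admissible, $f$ is bounded and continuous on $U$, and $c_1(\ov P+\ov H)\ge0$ on $U$ for some ample $\ov H$. We put $\ov P_0=\ov N-\ov Z$ and $\hgt(\ov P)=\ov P^{d+1}/(d+1)!$.
\end{definition}

Products of tame bundles are those of \cite[\S4.1]{BK}, extended by linearity. By \cite[\S\S2.7, 3.2 and 4.1]{BK}, they are symmetric and multilinear. If $(0,f)$ is a difference of tame bundles, then
\[
(0,f)\cdot\ov P_1\cdots\ov P_d=\int_Uf\,c_1(\ov P_1)\cdots c_1(\ov P_d),
\]
and the total mass of this measure is the geometric intersection number. In particular, the \emph{relative energy} is
\[
I(\ov P)=\hgt(\ov P)-\hgt(\ov P_0)=\frac1{(d+1)!}\sum_{j=0}^d\int_Uf\,c_1(\ov P)^jc_1(\ov P_0)^{d-j}.
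\]

We shall use the following \emph{continuity property}. Let $\ov N$ converge in a finite-dimensional space, let $Z$ converge as in Lemma~\ref{lem:poly}(i), and let $f$ converge boundedly and locally uniformly, with a common $\ov H$. Then the measures converge against bounded continuous functions on $U$, and the products converge. Indeed, geometric and arithmetic products of nef bundles are continuous in the boundary topology \cite[\S4.1]{YZ}. The measures converge locally by Bedford--Taylor theory, and no mass is lost because the total masses converge.

If $X$ is twisted, we use no integral model. Then only geometric products, products with a factor $(0,f)$, and $I(\ov P)$ are defined. An identity involving heights is then to be read as the difference of its instances for $\ov P$ and $\ov P_0$.

\subsection{The boundary formula}
Let $Z$ be differentiable on open cones. We say that a tame bundle $\ov P$ \emph{has traces} if, for each $G$ and each $\rho$ in its open cone with $|\rho|=1$, the function $f$ has a limit $f_x(C_0)$ as $C\to C_0\in U_G$ and $y/|y|\to\rho$, and this limit depends on $\rho$ only through $x=\nabla Z(\rho)$. We then put
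\[
\ov P_{G,x}=\Big(\ov N-\sum_ex_e\ov D_e\Big)\Big|_{X_G}-\ov{Z_x}+(0,f_x).
\]
For $f=0$ this makes sense for every admissible $Z$. We also require that the $\ov P_{G,x}$ be tame, and that they be semipositive after adding a common $\ov H$.

\begin{proposition}\label{prop:bd}
If $\ov P$ has traces, then
\begin{equation}\label{eq:bd}
\frac1{d!}\Big(\ov Z\cdot\ov P^d-\int_UZ(y)\,c_1(\ov P)^d\Big)=\sum_{G\ne X}\frac1{a_G}\int_{\partial^\circ\Delta_G}Z(\nu(x))\hgt(\ov P_{G,x})\,\dd\sigma(x),
\end{equation}
where $\sigma$ is Euclidean hypersurface measure.
\end{proposition}

\begin{proof}
Let $Z'\ge0$ be conical and linear on the cones of an iterated barycentric subdivision. It is a difference of admissible functions. Replace $\ov Z$, $Z(y)$ and $Z(\nu)$ in \eqref{eq:bd} by $\ov{Z'}$, $Z'(y)$ and $Z'(\nu)$, and call the two sides $T(\ov P)$ and $B(\ov P)$. We shall prove that $Z'(y)$ is integrable and that $T=B$. The proposition follows by letting $Z'$ tend to $Z$. For fixed $Z$, both sides are polynomials of degree at most $d$ in $\ov P$. So we may add a large multiple of $\ov H$ and assume that all bundles are semipositive and that $\ov P_0$ is nef.

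\emph{Step 1: $f=0$ and $Z$ is polyhedral with rational normals.} By continuity, we may take all data rational. On a toroidal modification, the usual induction formula gives $d!\,T=\sum_\rho Z'(\rho)\,(\ov P|_{D_\rho})^d$. The sum runs over the toroidal prime divisors, and $\rho$ is the primitive vector of $D_\rho$.

If $\rho$ lies in the open cone of $G$, then $D_\rho$ is covered by a modification of a toric bundle over $X_G$, on which the metric is invariant under the compact torus. We pull this back to a scheme covering $X_G$. The sections of $kP$ decompose under the torus. The weights are the lattice points $kx$, with $x$ in the face of $\Delta_G$ normal to $\rho$. The weight space, with its supremum norm, is the lattice of sections of $k\ov P_{G,x}$.

The decomposition is orthogonal up to polynomial factors in $k$. The bundles $\ov P_{G,x}$ are nef and piecewise affine in $x$ on a fixed model, so the arithmetic Hilbert--Samuel formula \cite{Mo} holds for them uniformly in $x$. Summing over the weights, we find that $(\ov P|_{D_\rho})^d/d!$ is the integral of $\hgt(\ov P_{G,x})$ over the face, for the lattice measure. Multiplied by $Z'(\rho)$, this measure becomes $Z'(\nu)\dd\sigma$. Hence $T=B$. In the twisted case, one uses instead the asymptotics of ratios of volumes of unit balls \cite{BB}.

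\emph{Step 2: $f=0$.} Apply Step~1 to the functions $Z^j$ of Lemma~\ref{lem:poly}. The right-hand sides converge by part (ii) of that lemma, the continuity property, and dominated convergence over the lines parallel to $\one$. The products on the left converge too. It remains to show that $|y|$ is uniformly integrable for the measures $c_1(\ov N-\ov{Z^j})^d$.

Consider a chart with set of branches $E$. The curvature is bounded above by a fixed K\"ahler form plus $-\sum\partial_e\partial_{e_1}Z^j\,\frac i\pi\,\partial y_e\wedge\bar\partial y_{e_1}$. Expand the determinant in principal minors, after smoothing $Z^j$ if necessary. This bounds the image of the measure by a constant times
\[
\sum_{I\subsetneq E}\mathrm{MA}_{y_I}\big(-Z^j(\,\cdot\,,y_J)\big)\otimes e^{-2|t_J|}\dd t_J,\qquad J=E\setminus I,
\]
where $\mathrm{MA}$ is the real Monge--Amp\`ere measure. The term $I=E$ vanishes by homogeneity.

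Fix $y_J$, and put $W^j(x)=Z^j_x(y_J)$ on $\Delta_I^j$. This is a convex, non-increasing function with values in $[0,c|y_J|]$. Under the gradient map, $\mathrm{MA}_{y_I}$ becomes Lebesgue measure on a subset of a fixed box, and $|y_I|$ becomes $-\partial_{\one}W^j$. These non-negative functions converge almost everywhere. The integral of $-\partial_{\one}W^j$ along a segment parallel to $\one$ starting at $x^j$ is a difference of two values of $W^j$. By Lemma~\ref{lem:poly}(ii), it converges to the integral of the limit. So $\partial_{\one}W^j$ converges in $L^1$ by Scheff\'e's lemma, with norms at most $c'|y_J|$. Integration over $t_J$ proves uniform integrability.

\emph{Step 3: the general case.} Polarize $T$ and $B$ to symmetric multi-affine functions of $d$ bundles $\ov P_i=\ov P_0+(0,f_i)$, where each $f_i$ is either smooth on $X$ or equal to $f$. We use induction on the number of $f_i$ equal to $f$. Step~2 starts the induction. Put $\Theta=c_1(\ov P_2)\cdots c_1(\ov P_d)\ge0$ and $b=Z'(y)$. For $R>0$, symmetry of the product gives
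\[
\int\min(b,R)\,\ddc f_1\wedge\Theta=\int f_1\,\ddc\min(b,R)\wedge\Theta .
\]
The right side is bounded in $R$. Hence $b$ remains integrable when $\ov P_0$ is replaced by $\ov P_1$. This replacement changes $T$ by
\[
T'(Z',f_1)=\lim_{R\to\infty}\int f_1\,\ddc\max(b-R,0)\wedge\Theta .
\]
The measure in this integral is supported on $\{b\ge R\}$. Since $b$ is a difference of quasi-plurisubharmonic functions, it dominates $\one_{\{b>R\}}\ddc b\wedge\Theta$, whose total variation tends to zero. So $T'(Z',f_1)\ge0$ whenever $f_1\ge0$ on $\{b\ge R\}$ for some $R$. The same holds for linear combinations of $f$ and smooth functions.

The same replacement changes $B$ by $B'(Z',f_1)=\int Z'f_1\,\dd\kappa$. Here $\kappa$ is a finite positive measure on the compact space of pairs consisting of a point of $X$ and a direction. It is carried by pairs in which the point lies in some $U_G$ and the direction lies in the open cone of $G$. By the trace hypothesis, the upper and lower semicontinuous extensions of $f$ to this space agree $\kappa$-almost everywhere.

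Given $\varepsilon>0$, we can therefore write $Z'=\sum Z'_k$ using the hat functions of a fine subdivision, and find smooth functions $f_k^\pm$ such that
\[
f_k^-\le f\le f_k^+\ \text{ where $Z'_k(y)$ is large},\qquad\sum_kB'(Z'_k,f_k^+-f_k^-)<\varepsilon .
\]
By induction, $T'=B'$ on smooth functions. Positivity gives $|T'(Z',f)-B'(Z',f)|<\varepsilon$.
\end{proof}

\section{The cutting formula}\label{sec:cut}

\subsection{Heights as sums over stable graphs}
Let $(L,Z)$ be standard, and fix smooth metrics on the $\psi_i$. Let $\Lb(L,Z)$ be the adelic bundle $\sum L_i^2\ov\psi_i-\ov Z$ with its archimedean weight replaced by $-A_{L,Z}$. It is tame and semipositive by Lemma~\ref{lem:deg}(i) and Proposition~\ref{prop:psh}. By Lemma~\ref{lem:deg}(ii) it has traces, namely
\begin{equation}\label{eq:trace}
\Lb(L,Z)_{G,x}=\Lb((L,\sqrt x),Z_x).
\end{equation}
These are semipositive, because their weights are locally uniform limits of plurisubharmonic functions. Put
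\[
c_G(x)=\sum_{I\subseteq E(G)}(-1)^{|E(G)\setminus I|}\,\one_{\Delta_I}(x_I),\qquad x\in\R_{\ge0}^{E(G)} .
\]
This function has bounded support, and it vanishes if $G$ has a ramified node. For the other strata let $\Vh_G(L,x)$ be the height of the Strebel bundle with weights $(L,\sqrt x)$. Thus $\Vh_G$ is $\sum_v\Vh_{g(v),n(v)}\prod_{w\ne v}V_{g(w),n(w)}$, multiplied by the degree of $X_G$ over $\prod_v\Mb_{g(v),n(v)}$. Finally, put
\begin{equation}\label{eq:S}
S_X(L,Z)=\sum_G\frac1{a_G}\int c_G(x)\,\Vh_G(L,x)\,\dd x .
\end{equation}
For $X=\Mb_{g,n}$, the term $G=X$ is $\Vh_{g,n}(L)$.

\begin{theorem}\label{thm:cut}
Let $(L,Z)$ be standard.
\begin{enumerate}
\item If $X$ is untwisted, then $\hgt(\Lb(L,Z))=S_X(L,Z)$.
\item For every $X$, the difference $S_X(L,Z_r)-I(\Lb(L,Z_r))$ is a polynomial in $r$ and the $L_i^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\ov P_\tau=\Lb(L,\tau Z)=\ov N-\tau\ov Z+(0,f_\tau)$ for $0\le\tau\le1$. The functions $f_\tau$ are uniformly bounded and concave in $\tau$. The maximizing configuration $M_\tau$ is unique. So for $0<\tau<1$ the difference quotients converge boundedly and locally uniformly to $\dot f_\tau=Z(y)-Z(M_\tau)$. By multilinearity and the continuity property,
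\[
\frac{\dd}{\dd\tau}\hgt(\ov P_\tau)=\frac1{d!}\Big(-\ov Z\cdot\ov P_\tau^d+\int_U\big(Z(y)-Z(M_\tau)\big)\,c_1(\ov P_\tau)^d\Big).
\]
The term with $Z(M_\tau)$ vanishes by Proposition~\ref{prop:psh}(ii). Proposition~\ref{prop:bd} and \eqref{eq:trace} now give
\begin{equation}\label{eq:ode}
\frac{\dd}{\dd\tau}\hgt(\ov P_\tau)=-\sum_{G\ne X}\frac1{a_G}\int_{\partial^\circ(\tau\Delta_G)}Z(\nu)\,\hgt\big(\Lb((L,\sqrt x),(\tau Z)_x)\big)\,\dd\sigma .
\end{equation}
Points $x$ with a zero coordinate do not contribute. They form a null set if $|E(G)|\ge2$, and they have $Z(\nu)=0$ if $|E(G)|=1$. So the data on the right are standard.

The sum $S$ satisfies the same equation. Indeed, the derivative of $\one_{\tau\Delta_I}$ is $-Z(\nu)\dd\sigma$ on $\partial(\tau\Delta_I)$. Split this boundary according to the support $J\subseteq I$ of the normal. Up to a null set, the piece indexed by $J$ is the union of the fibres over $\partial^\circ(\tau\Delta_J)$. For fixed $J$, the alternating sum over $J\subseteq I\subseteq E(G)$ of the indicator functions of these fibres is the function $c$ of the slice. Summing over $G$ yields \eqref{eq:ode}, with $S_X$ and $S_{X_G}$ in place of $\hgt$.

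Both $\hgt$ and $S$ are continuous on $[0,1]$, and they agree at $\tau=0$. Induction on $d$ proves (i).

For (ii), put $Q_X=S_X-I$. At $\tau=0$ it is the height of $\sum L_i^2\ov\psi_i$, which is a polynomial. Let $\ov P_{0,\tau}=\ov N-\tau\ov Z$. Subtract from \eqref{eq:ode} the derivative $-\ov Z\cdot\ov P_{0,\tau}^d/d!$ of $\hgt(\ov P_{0,\tau})$, and apply \eqref{eq:bd} to the latter. This only involves differences, and it gives
\[
\frac{\dd Q_X}{\dd\tau}=-\frac1{d!}\int_UZ_r(y)\,c_1(\ov P_{0,\tau})^d-\sum_{G\ne X}\frac1{a_G}\int_{\partial^\circ(\tau\Delta_G)}Z_r(\nu)\,Q_{X_G}\,\dd\sigma .
\]
The first term is a polynomial, because $Z_r$ is quadratic in $r$. In the second, substitute $x=\tau\nabla Z_r(\nu)$. The Jacobian is a polynomial in $r$. By induction, $Q_{X_G}$ is a polynomial in the $L_i^2$, the $\sqrt\tau\,r_i$ and the $\sqrt\tau\,a_e(\nu)$, and $a_e(\nu)$ is linear in $r$. For fixed $(\tau,\nu)$, the integrand is therefore a polynomial of bounded degree in $r$ and the $L_i^2$. By interpolation, so is its integral.
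\end{proof}

\subsection{Three families of relations}

\begin{theorem}\label{thm:rel}
Let $g\ge1$ and $d=3g-3+n$.
\begin{enumerate}
\item \emph{(Theta relation.)} Fix $r$ with $\sum r_i=0$ and all $r_i\ne0$, and put $u_i=L_i^2-r_i^2\ge0$. As $u\to0$,
\[
S_{\Mb_{g,n}}(L,Z_r)=O(|u|^{d-g}).
\]
\item \emph{(Prym relation.)} For the sources $r=L$, the sum $S_{\Rb_{g,n}}(L,Z_L)$ is a polynomial in the $L_i^2$.
\item \emph{(String and dilaton equations.)} As $\varepsilon\to0$,
\begin{multline*}
\Vh_{g,n+1}(L,\varepsilon)=\sum_{i=1}^n\int_0^{L_i^2}\Big(\Vh_{g,n}(L^{i,x})+V_{g,n}(L^{i,x})\,\Vh_{0,3}(L_i,\varepsilon,\sqrt x)\Big)\dd x\\
+(2g-2+n)\,\varepsilon^2\,\Vh_{g,n}(L)+o(\varepsilon^2),
\end{multline*}
where $L^{i,x}$ is $L$ with $L_i$ replaced by $\sqrt x$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) For integral $r$, let $D=\sum r_ip_i$. Let $\ov\theta$ be the pull-back, by the section $D$ of the universal Jacobian, of the invariant adelic bundle attached to twice the principal polarization. It is nef, and it is minus the Deligne pairing $\langle D,D\rangle$ with N\'eron's local metrics \cite[\S\S6.1, 6.5]{YZ}. It is quadratic in $r$, so it extends to real $r$.

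At a finite place, N\'eron's pairing is the intersection pairing on the stable model corrected by the energy $Z_r$ of the reduction graph \cite{Zh}. At infinity it is the reduced area of Lemma~\ref{lem:nt}. An adelic bundle is determined by its local metrics \cite[Chapter~3]{YZ}. Hence $\ov\theta=\Lb(|r|,Z_r)$, where $|r|=(|r_i|)_i$.

The form $c_1(\ov\theta)$ is a pull-back of the Betti form, so $c_1(\ov\theta)^{g+1}=0$. Thus $(N\theta+H)^d=O(N^g)$ as $N\to\infty$. The essential minimum of $N\ov\theta+\ov H$ is at most $N$ times that of $\ov\theta+\ov H$. For a nef and big bundle, the fundamental inequality \cite[\S5.3]{YZ} bounds the arithmetic self-intersection by $d+1$ times the product of the degree and the essential minimum. So $(N\ov\theta+\ov H)^{d+1}=O(N^{g+1})$ for every ample $\ov H$. It follows that $\ov\theta{}^j$ has zero product with all smoothly metrized bundles if $j\ge g+2$. Hence
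\[
\hgt\Big(\ov\theta+\sum u_i\ov\psi_i\Big)=O(|u|^{d-g}).
\]
By Lemma~\ref{lem:deg}(i), $\Lb(L,Z_r)$ differs from $\ov\theta+\sum u_i\ov\psi_i$ by a uniformly bounded function. Both bundles are semipositive after adding $|u|\ov H$, so their mixed measures have total variation $O(|u|^{d-g})$. Now apply Theorem~\ref{thm:cut}(i).

(ii) By Lemma~\ref{lem:nt}, both $\Lb(|r|,Z_r)$ and its reference bundle are quadratic in $r$. So their relative energy is a polynomial in $r$. By Theorem~\ref{thm:cut}(ii), so is $S(|r|,Z_r)$. Changing the lift of $p_i$ changes the sign of $r_i$, so this polynomial is even in each variable.

(iii) Take the data of Definition~\ref{def:std}(b) with $\tau=1$ and $L_{n+1}=\varepsilon$. By Theorem~\ref{thm:cut}(i), the left side minus the sum is the height of a semipositive bundle $\ov P_\varepsilon$. Its underlying line bundle is $\pi^*\mathcal L(L)+\varepsilon^2\psi_{n+1}$, where $\pi$ forgets $p_{n+1}$. Write
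\[
\ov P_\varepsilon=\pi^*\Lb(L)+\varepsilon^2\Lb(0,\dots,0,1)+(0,f_\varepsilon).
\]
Filling in an annulus of type $\gamma_i$ gives a disc around $p_i$ whose logarithmic radius is at least $M_i+M_{\gamma_i}$, by Gr\"otzsch's inequality. Hence $f_\varepsilon\ge0$.

Conversely, start from the Strebel discs for $L$. If $p_{n+1}\in D_i$, cut $D_i$ along the circle through $p_{n+1}$. Shrink all domains slightly and add a small disc at $p_{n+1}$. This shows that $f_\varepsilon\to0$ pointwise on $U$. Since $\pi^*\Lb(L)$ is continuous, Hartogs' lemma makes the convergence uniform.

The mixed measures have mass $O(\varepsilon^2)$, so $f_\varepsilon$ changes the height by $o(\varepsilon^2)$. By the projection formula, the first two terms have height $(2g-2+n)\varepsilon^2\Vh_{g,n}(L)+O(\varepsilon^4)$.
\end{proof}

\section{The self-intersection of the Strebel line bundle}\label{sec:main}

\subsection{Elementary functions}
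A function on a rational polyhedral cone is \emph{elementary} if it has the form \eqref{eq:elem} on each chamber of a finite rational hyperplane arrangement. Put $\Lambda=\Q+\sum_p\Q\log p$.

\begin{lemma}\label{lem:elem}
\begin{enumerate}
\item The integral of an elementary function over the bounded fibres of a rational polyhedral cone is elementary.
\item The restriction of a continuous elementary function $F$ to a rational subspace is elementary. For rational $L$ and $v$ and small $t>0$, one has $F(L+tv)=F_0(t)+F_1(t)\log t$, where $F_0$ and $F_1$ are power series with coefficients in $\Lambda$.
\item If $L_1F$ and $L_2F$ are elementary, then so is $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Integrate one variable $t$ at a time. If $l$ involves $t$, a primitive of $P\log|l|$ is $Q\log|l|$ plus a polynomial, where $Q$ is the primitive of $P$ that is divisible by $l$.

(ii) Approach the subspace along $L+tv$, with $v$ rational. A form vanishing on the subspace contributes $\log t+\log|l(v)|$, and the divergent terms cancel by continuity. For the second assertion, restrict to the plane spanned by $L$ and $v$ and expand the logarithms.

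(iii) On a chamber, the functions $1$, $\log p$ and $\log|l|$, with $l$ primitive and taken up to sign, are linearly independent over $\Q[L]$. So the coefficients of $L_1F$ are divisible by $L_1$.
\end{proof}

\subsection{Genus zero}
Put $F(s)=\frac12s^2\log|s|$. The solution of the problem of three non-overlapping domains by L.\,I.~Kolbina \cite{Kol} states that
\begin{equation}\label{eq:03}
\Vh_{0,3}(L)=\sum_{\pm,\pm}F(L_1\pm L_2\pm L_3)-\sum_{i=1}^3F(2L_i).
\end{equation}

Let $n\ge4$. Evaluating at $p_i$ the differential with residues $\pm1$ at two other marked points gives a section $\sigma_i$ of $\psi_i$. Its divisor over $\Z$ is a sum of boundary divisors. For a boundary divisor $\delta$, put $k_\delta=\sum L_i^2\ord_\delta(\sigma_i)$.

Let $\mathcal G$ be the set of stable trees in which $p_1$ lies on a trivalent vertex that meets every edge. Put $\ell=\sqrt x$. If $G\in\mathcal G$ has one edge, and $p_j$ is the other marked point on that vertex, let
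\[
w_G=\frac1{2L_1}\big([L_1+L_j-\ell]_++[L_1-L_j-\ell]_+-[L_j-L_1-\ell]_+\big).
\]
If $G$ has two edges, let $w_G=[L_1-\ell_1-\ell_2]_+/L_1$.

\begin{proposition}\label{prop:g0}
With $d_G=\dim X_G$, one has
\begin{multline*}
(d+1)\Vh_{0,n}(L)-\sum_\delta k_\delta\Vh_\delta(L,0)\\
=\sum_{G\in\mathcal G}\int w_G\Big((d_G+1)\Vh_G+\sum_{e\in E(G)}(k_e-x_e)\frac{\partial\Vh_G}{\partial x_e}-\sum_\delta k_\delta\Vh_{G\cap\delta}(L,x,0)\Big)\dd x,
\end{multline*}
where the last sum runs over the boundary divisors of $X_G$. The function $\Vh_{0,n}$ is elementary.
\end{proposition}

\begin{proof}
Let $\sigma=\bigotimes\sigma_i^{L_i^2}$ and $\mu=c_1(\Lb(L))^d/d!$. By the induction formula and Lemma~\ref{lem:deg}, the left side is $-\int\log\Vert\sigma\Vert\,\dd\mu$.

We use two results of \cite[Theorems A1, A2, B4]{ABC}. First, the weights $w$, summed over all pairs of pants containing $p_1$, add up to one. Second, $\omega_K=\sum\dd\ell\wedge\dd t$ in combinatorial length and twist coordinates. By Proposition~\ref{prop:psh}(iii), the measure $\mu$ is therefore $\sum_G\int w_G\,\mu_{G,x}\,\dd x$. Here $\mu_{G,x}$ is obtained from the Strebel measure on $X_G$ by removing the discs at $e',e''$ and gluing with uniformly distributed twists.

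Fix a point of $U_G$, and let $\zeta_i,\zeta_{e'},\zeta_{e''}$ uniformize its Strebel discs. The plumbing $\zeta_{e'}\zeta_{e''}=s_e$ defines a holomorphic polydisc in $\Mb_{0,n}$, whose distinguished boundary is the twist torus. On this polydisc,
\[
\sigma=b(s)\prod_es_e^{k_e}\bigotimes_i\dd\zeta_i^{L_i^2},
\]
where $\log|b|$ is pluriharmonic.

Where $w_G>0$, the faces at the nodes of the three-pointed component are bounded by disjoint simple cycles. Stretching collars of these cycles gives uniformly quasiconformal maps between the surfaces with $|s_e|=1$ and those with $|s_e|$ near $1$. These maps are conformal outside collars that shrink to the seams. So $\log|b|$ is bounded, and its radial limit is $\log\Vert\sigma\Vert$. The mean of $\log\Vert\sigma\Vert$ over the torus is thus $\log|b(0)|$.

Now $|b(0)|$ is the norm of the leading coefficient of $\sigma$ along $X_G$, in the metric for which all the $\dd\zeta$ have norm one. Write $\Lb_x$ for the Strebel bundle on $X_G$. This metrized bundle is $\Lb_x+\sum(k_e-x_e)\partial_{x_e}\Lb_x$, and the leading coefficient has divisor $\sum k_\delta\delta$. As in the proof of Theorem~\ref{thm:cut}, we have $\partial_{x_e}\Vh_G=\partial_{x_e}\Lb_x\cdot\Lb_x^{d_G}/d_G!$. The induction formula on $X_G$ gives the stated identity.

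Finally, integrate by parts in $x_e$ and substitute $x=\ell^2$. The function $L_1w_G$ is continuous and piecewise linear, with bounded support in $\ell$. By induction and Lemma~\ref{lem:elem}, $L_1\Vh_{0,n}$ is elementary. By symmetry, so is $L_2\Vh_{0,n}$, and hence so is $\Vh_{0,n}$.
\end{proof}

\begin{example}
On $\Mb_{0,4}$ with $L=(1,0,0,0)$, the proposition gives $\ov\psi{}_1^{\,2}=-\frac13-\frac83\log2$. The same proof applies to $\Mb_{1,1}$, with the discriminant as a section of $12\psi$, the weight $[1-2\ell]_+$, and $a_G=2$. It gives
\[
12\,\ov\psi{}^{\,2}=\int_0^{1/2}\Vh_{0,3}(1,\ell,\ell)\,(1+24\ell-60\ell^2)\,\dd\ell=-\frac1{12}-\frac43\log2 .
\]
\end{example}

\subsection{A preparatory lemma}
Fix $g\ge1$. Let $R_n$ be the $\Q$-algebra spanned by the stable trees with one vertex of genus $g$, decorated by monomials in $\psi$-classes, with the usual product of strata. Let $\delta_S$ be the divisor on which the points of $S$ lie on a rational tail. For $\sum r_i=0$, put
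\[
\theta(r)=\sum_ir_i^2\psi_i-\sum_{|S|\ge2}r_S^2\,\delta_S,\qquad r_S=\sum_{i\in S}r_i .
\]

Suppose that, for all $n\ge1$ and $\sum k_i=3g-2+n$, we are given elements $\langle\psi_1^{k_1}\cdots\psi_n^{k_n}\rangle$ of a $\Q$-vector space. Suppose that they are symmetric and satisfy the string and dilaton equations of genus $g$. We extend the bracket to $R_n$ by integrating over the vertices of genus zero, and set it equal to zero in other degrees.

Let $\pi$ forget the point $b=n+1$. The string and dilaton equations at each vertex give the projection formula
\[
\langle\pi^*\alpha\cdot\eta\rangle=\langle\alpha\cdot\pi_*\eta\rangle,
\]
whenever $\eta$ is a divisor class, or the product of $\psi_b$ with a divisor class not involving $\psi_b$.

\begin{lemma}\label{lem:alg}
If $\langle\theta(r)^{g+2}\psi_1^{k_1}\cdots\psi_n^{k_n}\rangle=0$ for all $n$, $r$ and $k$, then the bracket is zero.
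\end{lemma}

\begin{proof}
On a stratum, $\theta$ restricts to the corresponding class $\theta$ on each vertex, and this class vanishes in genus zero. Let $(H_j)$ be the statement that $\langle\theta(r)^j\alpha\rangle=0$ for all $n$, all $r$ and all $\alpha\in R_n$. By the preceding remark, $(H_j)$ follows from its special case in which $\alpha$ is a monomial in the $\psi_i$. So $(H_{g+2})$ holds.

Assume $(H_{j+1})$, where $1\le j\le g+1$. We prove $(H_j)$ by induction on $n$. For $n=1$ we have $\theta=0$. For $n\ge2$, a monomial of the relevant degree $3g-2+n-j\ge1$ can be written as $\psi_a\beta$. We have $\theta(r,0)=\pi^*\theta(r)$. Half the derivative of $\theta(r+te_a,-t)$ at $t=0$ is
\[
\eta=r_a\psi_a-\sum_{a\in S,\,b\notin S}r_S\delta_S+\sum_{b\in S,\,a\notin S}r_S\delta_S .
\]
Differentiating $(H_{j+1})$ gives $\langle\pi^*(\theta^j\beta)\,\psi_b\,\eta\rangle=0$. The class $\pi_*(\psi_b\eta)$ is $(2g-2+n)r_a\psi_a$ plus boundary divisors. The boundary terms vanish by the induction on $n$. Hence $\langle\theta^j\psi_a\beta\rangle=0$ for $r_a\ne0$, and then for all $r$ by polynomiality.

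Thus $(H_1)$ holds. Since $\pi_*\theta(e_1-e_b)=2g$, we obtain $2g\langle\beta\rangle=\langle\pi^*\beta\cdot\theta(e_1-e_b)\rangle=0$ for every $\beta$.
\end{proof}

\subsection{The arithmetic self-intersection in arbitrary genus}

\begin{theorem}\label{thm:main}
For all $g\ge0$ and $n\ge1$ with $2g-2+n>0$, the function $\Vh_{g,n}$ is elementary. It is computed in finitely many steps by \eqref{eq:03}, Proposition~\ref{prop:g0} and the relations of Theorem~\ref{thm:rel}. In particular, $\Lb(L)^{3g-2+n}\in\Q+\sum_p\Q\log p$ for all rational $L$.
\end{theorem}

\begin{proof}
The function $\Vh_{g,n}$ is continuous on $\R_{\ge0}^n$, symmetric, and homogeneous of degree $2d+2$. We use induction on $g$. Genus zero is Proposition~\ref{prop:g0}, so let $g\ge1$.

Consider the sum \eqref{eq:S} for $Z=Z_r$. In the variables $(r,\ell)$, the function $c_G$ is constant on the chambers of a rational hyperplane arrangement. If all vertices of $G$ have genus less than $g$, its term is therefore elementary and known, by Lemma~\ref{lem:elem}. Every other $G\ne X$ is a tree whose vertex of genus $g$ has $m<n$ special points. The currents $a_e$ on such a tree are signed sums of the $r_i$, and
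\begin{equation}\label{eq:tree}
c_G(x)=\prod_e\big(-\one_{\{x_e<a_e^2\}}\big).
\end{equation}

\emph{The logarithmic part.} The term $G=X$ of the Prym relation is $N\Vh_{g,n}$, where $N$ is the degree of $\Rb_{g,n}$ over $\Mb_{g,n}$. Define $E_n$ recursively as $-1/N$ times the sum of the other terms, with each $\Vh_{g,m}$ replaced by $E_m$. Then $E_n$ is elementary, continuous, symmetric and homogeneous. We claim that
\[
U_n=\Vh_{g,n}-E_n
\]
is a polynomial in the $L_i^2$. By \eqref{eq:tree} and induction on $n$, the $U_m$ contribute to the Prym relation a polynomial in $r$ that is invariant under sign changes. So the claim follows from Theorem~\ref{thm:rel}(ii). By homogeneity we can write
\[
U_n=\sum_{k_1+\dots+k_n=d+1}\langle\psi_1^{k_1}\cdots\psi_n^{k_n}\rangle\prod_i\frac{L_i^{2k_i}}{k_i!}
\]
with real brackets, which remain to be determined.

\emph{The polynomial part.} Insert $\Vh_{g,n}=E_n+U_n$ into Theorem~\ref{thm:rel}(iii) at rational $L$, and compare the coefficients of $1$ and $\varepsilon^2$. By Lemma~\ref{lem:elem}(ii), the brackets satisfy the string and dilaton equations up to explicit elements of $\Lambda$.

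Next, insert it into Theorem~\ref{thm:rel}(i). The exponential of $-\sum r_S^2\delta_S$ is the sum over trees with the edge factors $-\int_0^{r_S^2}e^{x(\psi_{e'}+\psi_{e''})}\dd x$. So by \eqref{eq:tree}, the $U_m$ contribute
\[
\Big\langle\exp\Big(\theta(r)+\sum_iu_i\psi_i\Big)\Big\rangle ,
\]
and the rest of the sum is elementary. Take $L_i=|r_i|+tv_i$ with $r$ and $v$ rational, and expand in $t$. Since $r_i\ne0$, the substitution $u_i=2|r_i|tv_i+t^2v_i^2$ is formally invertible over $\Q$. Hence all coefficients of degree less than $d-g$ in $u$ are explicit elements of $\Lambda$. In degree $d-g-1$, these are the brackets $\langle\theta(r)^{g+2}\psi_1^{k_1}\cdots\psi_n^{k_n}\rangle$, up to factorials.

Lemma~\ref{lem:alg}, applied with values in $\R/\Lambda$, shows that all brackets lie in $\Lambda$. So $\Vh_{g,n}$ is elementary.

The lemma holds with values in any $\Q$-vector space. Hence each bracket is a finite rational combination of the left-hand sides of the linear equations just obtained. Their right-hand sides are explicit, which proves the assertion on computability. The last assertion follows from Lemma~\ref{lem:elem}(ii).
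\end{proof}

\end{document}
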